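\documentclass{amsart}
\title[Large Tate--Shafarevich groups]{Central values of sextic twists and large Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{propint}[thmint]{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remint}{Remark}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\norm}[1]{\lVert #1\rVert}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\cO}{\mathcal{O}}
\newcommand*{\cL}{\mathcal{L}}
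\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\fm}{\mathfrak{m}}
\newcommand*{\Nm}{\mathrm{N}}
\newcommand*{\dd}{\,\mathrm{d}}
\newcommand*{\sumf}{\sideset{}{^\flat}\sum}
\renewcommand*{\epsilon}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
De Weger conjectured that infinitely many elliptic curves over $\Q$ have a Tate--Shafarevich group of order at least $N^{1/2-\epsilon}$, where $N$ is the conductor. The best exponent known was $1/4$. We obtain the exponent $5/12$ unconditionally. On the Lindel\"of hypothesis, this is the exact exponent for curves with complex multiplication. We also find the asymptotic mean order of the Tate--Shafarevich group of the curves $y^2=x^3+k$ in analytic rank zero. Both results come from a first moment of central values of sextic twists by rational integers, twisted by an arbitrary periodic function.
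\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Cassels \cite{Cas64} showed that the Tate--Shafarevich group $\Sha(E)$ of an elliptic curve $E$ over $\Q$ can be arbitrarily large. How large it can be in terms of the conductor $N_E$ is unknown. Goldfeld \& Szpiro \cite{GS95} conjectured that $\#\Sha(E)\ll N_E^{1/2+\epsilon}$ and related this bound to the $abc$ conjecture. De Weger \cite{dW98} conjectured that their exponent is optimal, that is, that
\begin{equation}\label{eq:dw}
\#\Sha(E)\gg N_E^{\vartheta-\epsilon}\quad\text{for infinitely many $E$}
\end{equation}
holds with $\vartheta=1/2$. He derived this from several unproved conjectures.

Mai \& Murty \cite{MM94} obtained \eqref{eq:dw} with $\vartheta=1/4$ from the Birch and Swinnerton-Dyer formula, by means of quadratic twists of a fixed curve (see the introduction of \cite{GdW19} for an account of the problem). To our knowledge, this exponent has not been improved. The recent results of Hua \& Huang \cite{HH23} and Hua \cite{Hua26}, which are unconditional for curves with complex multiplication, give infinitely many $E$ with
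\[
\#\Sha(E)\geq N_E^{1/4}\exp\Bigl(c\sqrt{\log N_E/\log\log N_E}\Bigr).
\]

In this paper, we replace $1/4$ by $5/12$ (see Theorem~\ref{thm:B}). This falls short of de Weger's conjecture, which remains open, but it is the most that curves with complex multiplication can be expected to give (see Proposition~\ref{prop:C}). We use the Mordell curves
\[
E_k\colon y^2=x^3+k
\]
with $k=d^5$ and $d$ squarefree. The conductor of $E_{d^5}$ has size $d^2$, as for a quadratic twist, while its real period has size $d^{-5/6}$ instead of $d^{-1/2}$. The problem is thus to show that $L(E_{d^5},1)$ is not always small. We do so by computing a twisted first moment (see Theorem~\ref{thm:A}). The same moment determines the mean order of $\Sha(E_k)$ (see Theorem~\ref{thm:D}).

Lieman \cite{Lie94} treated the first moment of cubic twists by rational integers. Twists of any order $n$ have been studied by Friedberg, Hoffstein \& Lieman \cite{FHL03} and more recently by Diaconu, Ion, Pa\c{s}ol \& Popa \cite{DIPP26}, but there the twisting parameter runs over a field containing the $n$th roots of unity. Only about $X$ of the $X^2$ sextic twists of conductor $O(X^2)$ in such a family come from curves over $\Q$, so these results do not apply to our problem.

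We first recall the link between central values and $\Sha$. Let $E/\Q$ have complex multiplication. Denote by $\Omega_E$ the integral of its N\'eron differential over $E(\R)$ and by $c_p(E)$ its Tamagawa numbers. Completing work of Coates \& Wiles and of Rubin, Burungale \& Flach \cite[Corollary~2]{BF24} proved that if $L(E,1)\neq0$, then $E(\Q)$ and $\Sha(E)$ are finite and the Birch and Swinnerton-Dyer formula holds. Put $S(E):=\#\Sha(E)$ if $L(E,1)\neq0$, and $S(E):=0$ otherwise. In both cases,
\begin{equation}\label{eq:bsd}
L(E,1)=\frac{\Omega_E\,S(E)\prod_pc_p(E)}{(\#E(\Q)_{\mathrm{tors}})^2}\geq0.
\end{equation}

\subsection{Twisted moments}\label{sec:tm}

Fix $j\in\{1,5\}$ and $\varsigma\in\{-1,1\}$, and write
\[
E(d):=E_{\varsigma d^j}\qquad(d\geq1).
\]
Let $q_0:=2^83^7$. An integer $r\in[1,q_0]$ is \emph{admissible} if it is divisible neither by $2^6$ nor by $3^6$. For such an $r$, the curves $E(d)$ with $d\equiv r\pmod{q_0}$ and $p^2\nmid d$ for all $p\geq5$ have the same root number (see \eqref{eq:sign}). We denote it by $w_r$. A \emph{weight} is a function
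\[
\psi(d)=\prod_{p\geq5}\psi_p(v_p(d))\quad\text{with}\quad0\leq\psi_p(v)\leq1,\quad\psi_p(0)=\psi_p(1)=1.
\]

For $x\in\Z_p\setminus\{0\}$, the curve $E(x)$ is defined over $\Q_p$. Let $L_p(x,z)$ be its Euler factor at the point $1+z$, and let $w_p(x)$ be its local root number. For $p\geq5$, define
\begin{equation}\label{eq:locdef}
\begin{gathered}
\sigma_p(x):=w_p(x)(-1)^{v_p(x)(p-1)/2},\\
\cL_p^+(x):=\psi_p(v_p(x))L_p(x,0),\qquad\cL_p^-(x):=\sigma_p(x)\cL_p^+(x).
\end{gathered}
\end{equation}
For $p\leq3$, put $\cL_p^\pm(x):=L_p(x,0)$. If $W$ is periodic modulo $q$, we regard it as a function on $\Z_q:=\prod_{p\mid q}\Z_p$ and set
\begin{equation}\label{eq:I}
I^\pm(W):=\int_{\Z_q}W(x)\prod_{p\mid q}\cL_p^\pm(x_p)\dd x\;\prod_{p\nmid q}\int_{\Z_p}\cL_p^\pm(x)\dd x.
\end{equation}
The Haar measures have mass $1$. The product, taken over increasing $p$, converges by \eqref{eq:locint} below.

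\begin{thmint}\label{thm:A}
There exists $\delta>0$ with the following property. Let $r$ be admissible, let $\psi$ be a weight and let $\Phi$ be a smooth function supported in $[1,2]$. Let $q$ be a multiple of $q_0$. Let $W$ be periodic modulo $q$, supported on the class of $r$ modulo $q_0$, with $\abs{W}\leq1$. Then, for $X\geq2$,
\begin{multline*}
\sum_{d\geq1}W(d)\psi(d)L(E(d),1)\Phi\Bigl(\frac dX\Bigr)\\
=[I^+(W)+w_rI^-(W)]X\int_\R\Phi(x)\dd x+O\bigl(q^{29}X^{1-\delta}\bigr).
\end{multline*}
The implied constant depends on $\Phi$ alone.
\end{thmint}

\begin{remint}
We have not tried to optimise the exponents. The P\'olya--Vinogradov inequality gives an error term at least as large as the main term, so some further cancellation is needed. It comes from sextic Gauss sums, whose theory is due to Kubota and Patterson (see \cite{Kub66}, \cite{Pat87}). We pass from rational Gauss sums to Gauss sums over the Eisenstein integers as Baier \& Young \cite{BY10} do in the cubic case. The square factors of $d$ are a second difficulty. We treat them by inserting $\psi$ through finite Euler products that respect the functional equation. This is a variant of the correction polynomials used for multiple Dirichlet series (see \cite{BFH96}, \cite{FHL03}).
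\end{remint}

\subsection{Extremal orders}

Theorem~\ref{thm:A} and the resonance method of Soundararajan \cite{Sou08} lead to our main result.

\begin{thmint}\label{thm:B}
There exists $c>0$ such that, for every large $X$, there is a squarefree integer $d\in[X,2X]$ with the following properties. The curve $E\colon y^2=x^3+d^5$ has conductor $N_E=36d^2$, the groups $E(\Q)$ and $\Sha(E)$ are finite, and
\[
\#\Sha(E)\geq N_E^{5/12}\exp\Biggl(c\sqrt{\frac{\log N_E}{\log\log N_E}}\Biggr).
\]
\end{thmint}

In the other direction, we record a simple consequence of \eqref{eq:bsd}. The comparison of period and conductor behind it is not new: see the upper bounds of Goldfeld \& Lieman \cite{GL96}.

\begin{propint}\label{prop:C}
For every elliptic curve $E/\Q$ with complex multiplication, we have $S(E)\ll N_E^{5/12}L(E,1)$.
\end{propint}

\begin{remint}
The Lindel\"of hypothesis $L(E,1)\ll N_E^\epsilon$ thus implies that $5/12$ is exactly the upper limit of $\log\#\Sha(E)/\log N_E$ over the curves with complex multiplication and analytic rank zero.
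\end{remint}

\subsection{Mean orders}

Conjectures on the mean order of $\Sha$ in families of twists go back to Goldfeld \& Viola \cite{GV79}. See Delaunay \cite{Del05} for quadratic twists. We determine this mean for the family of all Mordell curves, and for the family used in Theorem~\ref{thm:B}.

\begin{thmint}\label{thm:D}
There exist $C_1>0$ and $C_5>0$ such that, as $X\to+\infty$,
\[
\sum_{\substack{0<\abs{k}\leq X\\k\text{ sixth-power-free}}}S(E_k)\sim C_1X^{7/6}
\qquad\text{and}\qquad
\sum_{\substack{1\leq d\leq X\\d\text{ squarefree}}}S(E_{d^5})\sim C_5X^{11/6}.
\]
\end{thmint}

\subsection{Notation}\label{sec:not}

We write $e(x):=e^{2\pi ix}$ and $\widehat\Phi(y):=\int_\R\Phi(x)e(-xy)\dd x$. The mean value of a periodic function $f$ on $\Z$ is $\langle f\rangle$. The number of primes dividing $b$ is $\omega(b)$, and their product is $\rad(b)$. We write $n\mid b^\infty$ if every prime factor of $n$ divides $b$. The quadratic character modulo $3$ is $\chi_{-3}$. The number $\epsilon>0$ is arbitrarily small and may change from line to line.

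Let $\zeta:=e(1/3)$ and $\cO:=\Z[\zeta]$, with norm $\Nm\alpha=\abs{\alpha}^2$. The function
\[
\check e(z):=e\bigl((z-\bar z)/\sqrt{-3}\bigr)
\]
is $\cO$-periodic on $\C$. For $a,b\in\cO$ with $b$ prime to $6$, the sextic residue symbol is $(a/b)_6$. It vanishes when $a$ and $b$ are not coprime. We denote by $\chi_b$ the Dirichlet character $m\mapsto(m/b)_6$.

The variables $\alpha$, $\beta$, $\gamma$ run over the elements of $\cO$ that are prime to $2$ and congruent to $1$ modulo $3$. Every ideal prime to $6$ has exactly one such generator. A superscript $\flat$ restricts a sum to the $\gamma$ with squarefree norm.

\section{Sextic tools}

\subsection{Reciprocity}\label{sec:rec}

Let $m_0:=6^4$. An element congruent to $1$ modulo $m_0$ is a sixth power in the completions of $\Q(\zeta)$ above $2$ and $3$. The reciprocity law for power residues \cite[Chapter~VI, \S8]{Neu99} therefore gives the first two of the following facts.

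\begin{enumerate}
\item[(R1)] For $a\neq0$, the symbol $(a/b)_6$ depends only on $b$ modulo $m_0a$.
\item[(R2)] If $a$ and $b$ are prime to $6$, then $(a/b)_6=\eta(a,b)(b/a)_6$. Here $\eta(a,b)$ is a root of unity that depends only on $a$ and $b$ modulo $m_0$, and equals $1$ if $a$ or $b$ is congruent to $1$ modulo $m_0$.
\item[(R3)] Let $\pi\nmid6\fm$ be a prime of $\cO$ with $6\nmid v_\pi(a)$. Then there exists $b\equiv1\pmod\fm$, prime to $6a$, with $(a/b)_6\neq1$.
\end{enumerate}
To obtain (R3), write $a=\pi^va'$ with $\pi\nmid a'$ and take for $b$ a primitive root modulo $\pi$ with $b\equiv1\pmod{m_0\fm a'}$. Then $(a/b)_6=(b/\pi)_6^v\neq1$.

Call $v=(c,d)\in\cO^2$ a \emph{row} if $c$ and $d$ are coprime and $d$ is prime to $6$, and put $\theta(v):=(c/d)_6$. Let $\Gamma(\fm)$ be the principal congruence subgroup of level $\fm$ in $\SL_2(\cO)$. We need the following form of Kubota's theorem \cite{Kub66}.

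\begin{lem}\label{lem:kub}
Let $T=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma(m_0)$. For every row $v$, we have
\[
\theta(vT)=\overline{(B/D)_6}\,\theta(v).
\]
\end{lem}

\begin{proof}
Write $vT=(c',d')=(cA+dC,cB+dD)$. If $B=0$, then $A=D=1$ and the result is clear. Let $B\neq0$.

Assume first that $c$ is nonzero and prime to $d'$. Since $c=c'D-d'C$, the element $D$ is prime to $d'$. By (R1),
\[
(c'/d')_6(D/d')_6=(c/d')_6=(c/d)_6(c/D)_6.
\]
By (R2), we have $(D/d')_6=(d'/D)_6=(c/D)_6(B/D)_6$. The result follows.

In general, choose $t\in m_0\cO$ such that $c+td$ is nonzero and prime to $d'$. Replace $v$ by $(c+td,d)$ and the second row of $T$ by $(C-tA,D-tB)$. This changes neither $vT$ nor $\theta(v)$, and by (R1) it does not change $(B/D)_6$.
\end{proof}

\subsection{Local invariants of the Mordell curves}\label{sec:loc}

Define
\begin{equation}\label{eq:nu}
\nu(\alpha):=(4\varsigma/\alpha)_6\,\frac{\bar\alpha}{\abs{\alpha}}\quad\text{if $j=1$},\qquad
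\nu(\alpha):=\overline{(4\varsigma/\alpha)_6}\,\frac{\alpha}{\abs{\alpha}}\quad\text{if $j=5$}.
\end{equation}
Away from the primes dividing $6k$, the $L$-function of $E_k$ is $\sum_\alpha\overline{(4k/\alpha)_6}\,\alpha\,\Nm\alpha^{-s}$ (see \cite[Chapter~18]{IR90}). Changing $\alpha$ into $\bar\alpha$ when $j=1$, we get
\begin{equation}\label{eq:series}
\prod_{p\nmid6d}L_p(d,z)=\sum_\alpha\frac{\nu(\alpha)\chi_\alpha(d)}{\Nm\alpha^{1/2+z}}\qquad(\re z>1/2).
\end{equation}
For $p\geq5$, put $\lambda_p(x):=\sum_{\Nm\alpha=p}\nu(\alpha)\chi_\alpha(x)$. This function is real, periodic modulo $p$ and bounded by $2$. If $p\nmid x$, then
\begin{equation}\label{eq:euler}
L_p(x,z)=\bigl(1-\lambda_p(x)p^{-1/2-z}+p^{-1-2z}\bigr)^{-1}.
\end{equation}
If $p\equiv2\pmod3$, then $\lambda_p=0$. Otherwise $\lambda_p$ is the sum of two conjugate terms, each a unimodular multiple of a character of order $6$. Hence
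\begin{equation}\label{eq:lam}
\langle\lambda_p\rangle=0,\qquad\langle\lambda_p^2\rangle=[1+\chi_{-3}(p)](1-1/p).
\end{equation}

Let $p\geq5$ and $v=v_p(d)$. We use the following facts (see \cite[Chapter~IV, \S\S9--10]{Sil94} and \cite[Proposition~2]{Roh93}).
\begin{itemize}
\item If $6\nmid v$, then $E(d)$ has additive reduction at $p$, with conductor exponent $2$, and $L_p(d,z)=1$.
\item If $6\mid v$, then the reduction is good and $L_p(d,z)=L_p(d/p^v,z)$.
\item If $v=1$, then the Kodaira type is $\mathrm{II}$ or $\mathrm{II}^*$, so that $c_p=1$.
\item The sign $w_p(d)$ depends only on $p$ and $v$. It is $1$ for $v=0$ and $(-1)^{(p-1)/2}$ for $v=1$. Thus $\sigma_p(d)=1$ for $v\leq1$.
\end{itemize}

Now let $d\equiv r\pmod{q_0}$ with $r$ admissible. Then $d/r$ lies in $1+8\Z_2$ and in $1+9\Z_3$, so it is the sixth power of a unit in $\Z_2$ and in $\Z_3$. The equations of $E(d)$ and $E(r)$ are therefore isomorphic over these two rings. Moreover, the part of $d$ prime to $6$ is determined modulo $4$ by $r$. It follows that the root number of $E(d)$ is
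\begin{equation}\label{eq:sign}
w(E(d))=w_r\prod_{p\geq5}\sigma_p(d),
\end{equation}
with $w_r$ independent of $d$.

Assume in addition that $k=\varsigma d^j$ is sixth-power-free. The equation of $E(d)$ is then minimal at every $p\geq5$. The real period of $\mathrm{d}x/2y$ is a constant multiple of $d^{-j/6}$. The torsion subgroup is trivial unless $k$ is a square, a cube or $-432$ (see \cite[Exercise~10.19]{Sil09}). Apart from these cases, \eqref{eq:bsd} reads
\begin{equation}\label{eq:shaL}
S(E(d))=A_r\,d^{j/6}\,\frac{L(E(d),1)}{\prod_{p\geq5}c_p(E(d))},
\end{equation}
where $A_r>0$ depends only on $r$, $j$ and $\varsigma$.

\subsection{Sums of Gauss sums}

For $d\in\cO$ prime to $6$, and for $\gamma$ of squarefree norm, define
\begin{equation}\label{eq:gauss}
g(d):=\sum_{c\in\cO/d\cO}(c/d)_6\,\check e(c/d),\qquad
\tau(\gamma):=\sum_{a\in\Z/\Nm\gamma\Z}\chi_\gamma(a)e(a/\Nm\gamma).
\end{equation}
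We have $\abs{g(d)}=\abs{d}$ if $d$ is squarefree, $g(d)=0$ otherwise, and
\begin{equation}\label{eq:twist}
g(dd')=(d/d')_6(d'/d)_6\,g(d)g(d').
\end{equation}
The character $\chi_\gamma$ is primitive modulo $\Nm\gamma$, so that $\abs{\tau(\gamma)}=\abs{\gamma}$.

\begin{lem}\label{lem:two}
There is a function $\xi_0$ on $\cO$, periodic modulo $3m_0$ and bounded by $1$, such that $\tau(\gamma)=\xi_0(\gamma)g(\gamma)$ for every $\gamma\neq1$ of squarefree norm.
\end{lem}

\begin{proof}
Write $\gamma=x+y\zeta$ and $n=\Nm\gamma=x^2-xy+y^2$. Then $y$ is nonzero and prime to $n$, and $\cO/\gamma\cO=\Z/n\Z$. For $a\in\Z$ we have $\check e(a/\gamma)=e(-ay/n)$. Hence $\tau(\gamma)=(-y/\gamma)_6\,g(\gamma)$. It suffices to show that the square and the cube of $(y/\gamma)_6$ depend only on $\gamma$ modulo $3m_0$.

The symbols $(\bar\gamma/\gamma)_6$ and $(\gamma/\bar\gamma)_6$ are nonzero and complex conjugate. Thus (R2) gives $(\bar\gamma/\gamma)_6^2=\eta(\bar\gamma,\gamma)$. Since $\bar\gamma\equiv-y\sqrt{-3}\pmod\gamma$, the assertion on the square follows from (R1).

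The cube is the Jacobi symbol $\bigl(\frac yn\bigr)$. Write $y=2^iy_1$ with $y_1$ odd. As $n\equiv x^2\pmod{y_1}$, quadratic reciprocity gives
\[
\Bigl(\frac yn\Bigr)=\Bigl(\frac2n\Bigr)^i(-1)^{(y_1-1)(n-1)/4}.
\]
If $i\leq2$, this is determined by $x$ and $y$ modulo $16$. If $i\geq3$, then $n\equiv1\pmod8$ and the symbol is $1$.
\end{proof}

In the next two lemmas, $\fm$ is a positive integer divisible by $3m_0$. The function $\xi$ on $\cO$ is periodic modulo $\fm$, bounded by $1$ and supported on the elements prime to $\fm$. The function $U$ is smooth and supported in the annulus $1/2\leq\abs{z}\leq2$, and its derivatives of order at most $4$ are $O(1)$.

The first lemma is a weak form of a known property of Kubota's Dirichlet series (see \cite{Pat87}). We need it for arbitrary $\xi$ and $U$, with polynomial dependence on $\fm$, so we give a direct proof. It unfolds the mean square of an incomplete Eisenstein series, in the manner of Rogers \cite{Rog55}.

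\begin{lem}\label{lem:gauss}
For $R>0$, we have
\[
\sum_{d\in\cO}\xi(d)g(d)U(d/R)\ll\fm^{14}R^{7/3}.
\]
\end{lem}

\begin{proof}
We may assume that $R\geq1/2$. Fix $d_0$ prime to $\fm$. It suffices to show that the sum of $g(d)U(d/R)$ over $d\equiv d_0\pmod\fm$ is $O(\fm^{12}R^{7/3})$.

Put $\mathcal G:=\SL_2(\C)$ and $\Gamma:=\Gamma(\fm)$. Let $V$ be the set of rows congruent to $(0,d_0)$ modulo $\fm$. It is a single orbit of $\Gamma$. For $f$ smooth and compactly supported on $\C^2$, set
\[
F_f(h):=\sum_{v\in V}\theta(v)f(vh)\qquad(h\in\mathcal G).
\]
By Lemma~\ref{lem:kub}, the function $\abs{F_f}$ is left $\Gamma$-invariant. We claim that, if $f$ is supported in the ball of radius $\rho\geq1$, then
\begin{equation}\label{eq:L2}
\int_{\Gamma\backslash\mathcal G}\abs{F_f(h)}^2\dd h\ll\fm^2\rho^{14/3}\norm{f}_\infty^2.
\end{equation}
Denote by $h_1$ and $h_2$ the rows of the matrix $h$. Given $h_2$, the vector $h_1$ runs over a line $h_1^0+xh_2$ with $x\in\C$. We normalise the Haar measure as $\dd h=\dd x\dd h_2$.

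Expand the square and unfold along the $\Gamma$-orbits of pairs $(v,v')\in V^2$, on which $\theta(v)\overline{\theta(v')}$ is constant. Let $n:=\det(v,v')$. The stabiliser of $v$ in $\Gamma$ consists of the maps $w\mapsto w+t\det(v,w)v$ with $t\in\fm\cO$. If $n=0$, then $v'=v$, and this orbit contributes
\[
\ll\fm^2\int_{\C^2}\abs{f}^2\ll\fm^2\rho^4\norm{f}_\infty^2.
\]

If $n\neq0$, then $\mathcal G$ acts simply transitively on the pairs of vectors of determinant $n$. These pairs thus contribute $C(n)J(n)$, where $C(n)$ is the sum of $\theta(v)\overline{\theta(v')}$ over their $\Gamma$-orbits and
\[
J(n):=\int_{\mathcal G}f(h_2)\overline{f(-nh_1)}\dd h.
\]
We have $J(n)=0$ if $\abs{n}>\rho^2$, and
\[
J(n)\ll\norm{f}_\infty^2\int_{\norm{h_2}\leq\rho}\frac{\rho^2}{\abs{n}^2\norm{h_2}^2}\dd h_2\ll\frac{\rho^4}{\abs{n}^2}\norm{f}_\infty^2.
\]

To compute $C(n)$, we may assume that $\fm\mid n$, and we may fix $v=(c,d)$ with $d$ prime to $n$. The row $v'=(c',d')$ satisfies $cd'-dc'=n$. So it is determined by $d'$, whose class modulo $d$ is prescribed, and $c'$ is prime to $d'$ exactly when $n$ is. The stabiliser of $v$ moves $d'$ by the multiples of $\fm nd$. The orbits therefore correspond to the invertible classes $d'$ modulo $\fm n$ with $d'\equiv d_0\pmod\fm$. In particular $\abs{C(n)}\leq\abs{n}^2$. The elements $d$ and $d'$ are coprime, and
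\[
(c/d)_6(d'/d)_6=(n/d)_6,\qquad(c'/d')_6(d/d')_6=(-n/d')_6.
\]
By (R2), this gives
\[
\theta(v)\overline{\theta(v')}=\eta(d_0,d_0)\,(n/d)_6\,\overline{(-n/d')_6}.
\]
By (R1) and (R3), the sum over $d'$ vanishes unless $n=n_0n_1^6$ with $n_0\mid\fm^\infty$. The number of such $n$ with $\abs{n}\leq\rho^2$ is
\[
\ll\rho^{2/3}\sum_{n_0\mid\fm^\infty}\abs{n_0}^{-1/3}\ll\fm\rho^{2/3}.
\]
This proves \eqref{eq:L2}.

Fix a smooth compactly supported function $\varphi$ on $\C$ with $\sum_{t\in\cO}\varphi(z+t)=1$, and take
\[
f(c,d):=U(d/R)\,\varphi\bigl(c/(\fm d)\bigr)\,\check e(c/d).
\]
Then $F_f(1)$ is the sum that we want to estimate, and we may take $\rho\asymp\fm R$. A left-invariant vector field on $\mathcal G$ maps $F_f$ to $F_{Df}$, where $D$ is a linear vector field on $\C^2$. On the support of $f$, we have $c/d\ll\fm$. Each of the first four such derivatives thus costs a factor $O(\fm^2)$ in the supremum norm. Apply Sobolev's inequality, with four derivatives in real dimension $6$, on a fixed neighbourhood of $1$ that injects into $\SL_2(\cO)\backslash\mathcal G$. With \eqref{eq:L2}, we obtain
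\[
F_f(1)\ll\fm^8\cdot\fm(\fm R)^{7/3}\leq\fm^{12}R^{7/3}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:tau}
For $G\geq1$, we have
\[
\sumf_\gamma\xi(\gamma)\tau(\gamma)U(\gamma/\sqrt G)\ll\fm^{14}G^{3/2-1/45}.
\]
\end{lem}

\begin{proof}
We may assume that $G>4$, so that $\gamma\neq1$. By Lemma~\ref{lem:two}, we may replace $\tau$ by $g$, and absorb $\xi_0$ and the congruence modulo $3$ into $\xi$. The sum $g(\gamma)$ vanishes unless $\gamma$ is squarefree. A squarefree $\gamma$ has squarefree norm if and only if no rational prime divides it. By M\"obius inversion, we have to estimate
\[
\sum_{\substack{s\geq1\\(s,\fm)=1}}\mu(s)\sum_{d\in\cO}\xi(sd)g(sd)U(sd/\sqrt G).
\]
Let $s_0:=G^{1/45}$. The terms with $s>s_0$ contribute $O(G^{3/2}/s_0)$. For $s\leq s_0$, we use \eqref{eq:twist}. By (R1), the function $d\mapsto\xi(sd)(s/d)_6(d/s)_6$ is periodic modulo $\fm s$, and it is supported on the elements prime to $\fm s$. By Lemma~\ref{lem:gauss}, these terms contribute
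\[
\ll\sum_{s\leq s_0}s(\fm s)^{14}(\sqrt G/s)^{7/3}\ll\fm^{14}s_0^{14}G^{7/6}=\fm^{14}G^{3/2-1/45}.\qedhere
\]
\end{proof}

\subsection{Short character sums}

\begin{lem}\label{lem:short}
Let $G\geq1$ and $y\geq1$. Uniformly in the integers $\ell\geq1$ and $c$,
\[
\sumf_{\substack{\Nm\gamma\leq G\\(\gamma,\ell)=1}}\ \Biggl\lvert\sum_{\substack{1\leq k\leq y\\k\equiv c\ (\mathrm{mod}\ \ell)}}\chi_\gamma(k)\Biggr\rvert\ll G^{1+\epsilon}\bigl(y^{1/2}+yG^{-1/80}\bigr).
\]
\end{lem}

\begin{proof}
Suppose that $y>G^{2/5}$. The term $\gamma=1$ is at most $y$. For $\gamma\neq1$, the inner sum is $\chi_\gamma(\ell)$ times a sum of $\chi_\gamma$ over an interval of length $O(y)$. By Burgess's bound \cite[Theorem~12.6]{IK04}, it is $O(y^{1/2}G^{3/16+\epsilon})$, hence $O(yG^{-1/80+\epsilon})$.

Suppose that $y\leq G^{2/5}$. The sum over $\gamma$ of the squares of the absolute values is
\[
\ll\sum_{k,k'\leq y}\Bigl\lvert\sum_\alpha\chi_\alpha(k)\overline{\chi_\alpha(k')}e^{-\Nm\alpha/G}\Bigr\rvert.
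\]
The map $(\alpha)\mapsto\chi_\alpha(k)\overline{\chi_\alpha(k')}$ is a ray class character modulo $m_0kk'$. By (R3), it can be principal only if $kk'$ is a square times a divisor of $6$. This happens for $O(y^{1+\epsilon})$ pairs, each of which contributes $O(G)$. In the other cases, its $L$-function is entire. The modulus has norm $O(y^4)$, so the convexity bound shows that the $L$-function is $O(y^{1+\epsilon}(1+\abs{t}))$ at $1/2+it$. By Mellin inversion, the sum over $\alpha$ is then $O(G^{1/2}y^{1+\epsilon})$. The total is
\[
\ll y^\epsilon(Gy+G^{1/2}y^3)\ll G^\epsilon(Gy+G^{9/10}y^2),
\]
and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{An exact formula for the central value}\label{sec:exact}

Fix an admissible $r$ and a weight $\psi$. Put $w^+:=1$ and $w^-:=w_r$. In what follows, $(b,n)$ runs over the pairs of positive integers such that
\begin{equation}\label{eq:pairs}
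(b,6)=1,\qquad\rad(b)^2\mid b,\qquad\frac{b}{\rad(b)}\Bigm|n,\qquad n\mid(6b)^\infty.
\end{equation}
Let $b^*$ be the product of the primes $p\mid b$ with $6\mid v_p(b)$. The point of the next lemma is that a square factor of $d$ always comes with a shorter sum over $\alpha$.

\begin{lem}\label{lem:exact}
There are $\kappa\asymp1$ and functions $c^\pm_{b,n}$ such that, for $d\equiv r\pmod{q_0}$,
\[
\psi(d)L(E(d),1)=\sum_\pm w^\pm\sum_{(b,n)}c_{b,n}^\pm(d)\sum_\alpha\frac{\nu(\alpha)\chi_\alpha(d)}{\sqrt{\Nm\alpha}}\exp\Bigl(-\frac{n\Nm\alpha}{\kappa d}\Bigr).
\]
We have $c^\pm_{b,n}(d)\ll30^{\omega(b)}$. Moreover, $c^\pm_{b,n}(d)$ vanishes unless $d=bm$ with $(m,b)=1$, and it then depends only on $m$ modulo $b^*$.
\end{lem}

\begin{proof}
Let $p\geq5$ with $v:=v_p(d)\geq2$, and write $\sigma=\sigma_p(d)$. Put $h_p:=v-1$ if $6\nmid v$ and $h_p:=v$ if $6\mid v$. Define a polynomial $Q_p$ by $Q_p(p^{-z})=L_p(d,z)^{-1}$. It is $1$ if $6\nmid v$, and it has degree $2$ otherwise. Set
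\begin{align*}
P_p^+(u)&:=Q_p(u)+[\psi_p(v)-(1+\sigma)Q_p(1)]u^{h_p}+\sigma u^{2h_p}Q_p(1/u),\\
P_p^-(u)&:=\sigma u^{2h_p}P_p^+(1/u).
\end{align*}
The polynomial $P_p^-$ is obtained from $P_p^+$ by multiplying the middle term by $\sigma$. We have $P_p^+(1)=\psi_p(v)$ and $P_p^-(1)=\sigma\psi_p(v)$. Since $h_p\geq\deg Q_p$,
\begin{equation}\label{eq:PQ}
\frac{P_p^\pm(u)}{Q_p(u)}=1+\sum_{i\geq v-1}c_{p,i}^\pm u^i,\qquad\abs{c_{p,i}^\pm}\leq4\Bigl(\frac{1+p^{-1/2}}{1-p^{-1/2}}\Bigr)^2\leq30.
\end{equation}
These coefficients depend on $d$ only through $v$ and, when $6\mid v$, through $d/p^v$ modulo $p$.

Define
\begin{equation}\label{eq:Lz}
\cL_p^\pm(d,z):=
\begin{cases}
P_p^\pm(p^{-z})L_p(d,z)&\text{if $p\geq5$ and $p^2\mid d$,}\\
L_p(d,z)&\text{otherwise.}
\end{cases}
\end{equation}
This makes sense for $d\in\Z_p\setminus\{0\}$, and $\cL_p^\pm(d,0)=\cL_p^\pm(d)$. The functions
\[
L^\pm(z):=\prod_p\cL_p^\pm(d,z)=L(E(d),1+z)\prod_{p\geq5,\ p^2\mid d}P_p^\pm(p^{-z})
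\]
are entire, and $L^+(0)=\psi(d)L(E(d),1)$.

By \S\ref{sec:loc}, we have $\sqrt{N_{E(d)}}\prod_pp^{h_p}=2\pi\kappa d$, where the product is over the same primes and $\kappa$ depends only on $r$, $j$ and $\varsigma$. Also
\[
p^{h_pz}P_p^+(p^{-z})=\sigma p^{-h_pz}P_p^-(p^z).
\]
The functional equation of $L(E(d),s)$ and \eqref{eq:sign} now give
\[
(\kappa d)^z\Gamma(1+z)L^+(z)=w_r(\kappa d)^{-z}\Gamma(1-z)L^-(-z).
\]
Move the line of integration of $L^+(z)\Gamma(z)(\kappa d)^z$ from $\re z=2$ to $\re z=-2$. We find
\[
L^+(0)=\sum_\pm\frac{w^\pm}{2\pi i}\int_{(2)}L^\pm(z)\Gamma(z)(\kappa d)^z\dd z.
\]

The function $L^\pm(z)$ is the product of \eqref{eq:series}, of the series \eqref{eq:PQ} at $u=p^{-z}$, and of $L_2(r,z)L_3(r,z)$. The last factor is a power series in $2^{-z}$ and $3^{-z}$ with bounded coefficients. Multiply out, and let $b$ be the product of the $p^{v_p(d)}$ over the primes $p\geq5$ at which a nonconstant term of \eqref{eq:PQ} is chosen. This gives
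\begin{equation}\label{eq:expand}
L^\pm(z)=\sum_{(b,n)}\frac{c_{b,n}^\pm(d)}{n^z}\sum_\alpha\frac{\nu(\alpha)\chi_\alpha(d)}{\Nm\alpha^{1/2+z}},
\end{equation}
with coefficients as stated. It remains to integrate term by term.
\end{proof}

\section{Twisting by a periodic function}

This section contains the proof of Theorem~\ref{thm:A}. Implied constants may depend on $\Phi$ and $\epsilon$.

\subsection{The nonzero frequencies}\label{sec:off}

Let $q$ and $t$ be positive integers and let $M,Y>0$. Let $f$ be periodic modulo $q$ with $\abs{f}\leq1$. Put $K:=Y/M$ and
\begin{align*}
\Phi_\alpha(x)&:=\Phi(x)\exp\Bigl(-\frac{\Nm\alpha}{Yx}\Bigr),\\
\Delta(\alpha)&:=\sum_{m\geq1}f(m)\chi_\alpha(m)\Phi_\alpha\Bigl(\frac mM\Bigr)-M\langle f\chi_\alpha\rangle\widehat\Phi_\alpha(0),\\
\cE&:=\sum_\alpha\frac{\nu(\alpha)\chi_\alpha(t)}{\sqrt{\Nm\alpha}}\Delta(\alpha).
\end{align*}

\begin{prop}\label{prop:off}
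Let $X\geq2$ and assume that $q$, $t$, $M$, $1/M$ and $Y$ are at most $X^3$. Then
\begin{align}
\label{eq:a}\cE&\ll qY,\\
\label{eq:b}\cE&\ll X^\epsilon q^2Y\min(K,Y)^{-1/320}&&\text{if $K\geq1$ and $Y\geq1$,}\\
\label{eq:c}\cE&\ll X^\epsilon q^{29}t^{14}(1+K)^{14}Y^{1-1/180}&&\text{if $Y\geq1$.}
\end{align}
\end{prop}

\begin{proof}
Let $\cB_q$ be the set of $\beta$ such that every prime $p\mid\Nm\beta$ satisfies $p\mid q$ or $p^2\mid\Nm\beta$. For fixed $a>1/2$, the Euler product shows that
\begin{equation}\label{eq:B}
\sum_{\beta\in\cB_q}\Nm\beta^{-a}\ll q^\epsilon.
\end{equation}
Every $\alpha$ factors uniquely as $\beta\gamma$, where $\beta\in\cB_q$ and $\Nm\gamma$ is squarefree and prime to $q\Nm\beta$. Let $\ell$ be the least common multiple of $q$ and $\rad(\Nm\beta)$. It is a period of $f\chi_\beta$, and
\begin{equation}\label{eq:ell}
\ell\leq q\sqrt{\Nm\beta}.
\end{equation}
Poisson summation modulo $\ell\Nm\gamma$ and the Chinese remainder theorem give
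\begin{equation}\label{eq:poisson}
\Delta(\alpha)=\frac{M\chi_\gamma(\ell)\tau(\gamma)}{\Nm\gamma}\sum_{k\neq0}\overline{\chi_\gamma(k)}\,f_\beta(k,\Nm\gamma)\,\widehat\Phi_\alpha\Bigl(\frac{kM}{\ell\Nm\gamma}\Bigr),
\end{equation}
where
\[
f_\beta(k,n):=\frac1\ell\sum_{x\bmod\ell}f(nx)\chi_\beta(nx)e(kx/\ell).
\]
This function is bounded by $1$ and periodic modulo $\ell$ in each variable. For every $A>0$,
\begin{equation}\label{eq:decay}
\widehat\Phi_\alpha(y)\ll_A(1+\abs{y})^{-A}e^{-\Nm\alpha/(4Y)}.
\end{equation}
Therefore
\[
\Delta(\alpha)\ll\ell\sqrt{\Nm\gamma}\,e^{-\Nm\alpha/(4Y)}\leq q\sqrt{\Nm\alpha}\,e^{-\Nm\alpha/(4Y)},
\]
which proves \eqref{eq:a}.

Let $1\leq B\leq X$. By the same bound and \eqref{eq:B}, the terms with $\Nm\beta>B$ contribute
\begin{equation}\label{eq:tail}
\ll qY\sum_{\beta\in\cB_q,\ \Nm\beta>B}\Nm\beta^{-1}\ll q^{1+\epsilon}YB^{-1/3}.
\end{equation}
There remain $O(B)$ values of $\beta$. Insert a smooth partition of unity $\sum_G\Psi(\Nm\gamma/G)=1$, where $G=1,2,4,\dotsc$ and $\Psi$ is supported in $[1/2,2]$. By \eqref{eq:decay}, at the cost of an error $O(1)$, we may restrict to
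\begin{equation}\label{eq:ranges}
G\leq X^\epsilon Y/\Nm\beta,\qquad0<\abs{k}\leq K_1:=X^\epsilon\ell G/M.
\end{equation}
Let $\cE(\beta,G)$ be the contribution of a given pair $(\beta,G)$. Its absolute value is at most
\begin{multline}\label{eq:piece}
\frac{M}{\sqrt{\Nm\beta}}\Biggl\lvert\sumf_\gamma\frac{\nu(\gamma)\chi_\gamma(t\ell)\tau(\gamma)}{\Nm\gamma^{3/2}}\Psi\Bigl(\frac{\Nm\gamma}G\Bigr)\\
\times\sum_{0<\abs{k}\leq K_1}\overline{\chi_\gamma(k)}\,f_\beta(k,\Nm\gamma)\,\widehat\Phi_{\beta\gamma}\Bigl(\frac{kM}{\ell\Nm\gamma}\Bigr)\Biggr\rvert.
\end{multline}
The coprimality condition on $\gamma$ is enforced by $\chi_\gamma(\ell)$. We estimate \eqref{eq:piece} in two ways.

First we use cancellation in $k$. Split the inner sum according to the sign of $k$ and its class modulo $\ell$, so that $f_\beta$ no longer depends on $k$. The factor $\widehat\Phi_{\beta\gamma}$ is $O(1)$, and its derivative with respect to $k$ is $O(X^\epsilon/K_1)$ uniformly in $\gamma$. Partial summation and Lemma~\ref{lem:short} give
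\[
\cE(\beta,G)\ll X^\epsilon\frac{M\ell}{\sqrt{\Nm\beta}}\bigl(K_1^{1/2}+K_1G^{-1/80}\bigr).
\]
By \eqref{eq:ell} and \eqref{eq:ranges}, we have $K_1\ll X^\epsilon qK$ and $MK_1G^{-1/80}\ll X^\epsilon qY^{79/80}$. Put $Z:=\min(K,Y)$ and assume that $Z\geq1$. With \eqref{eq:tail}, we obtain
\[
\cE\ll X^\epsilon q^2Y\bigl(B^{-1/3}+BZ^{-1/80}\bigr).
\]
The choice $B=Z^{3/320}$ proves \eqref{eq:b}.

Next we fix $k$ and use cancellation in $\gamma$. By \eqref{eq:nu} and (R1),
\[
\nu(\gamma)\chi_\gamma(t\ell)\overline{\chi_\gamma(k)}f_\beta(k,\Nm\gamma)=\xi(\gamma)(\gamma/\abs{\gamma})^{\pm1},
\]
where $\xi$ is bounded by $1$, periodic modulo $\fm:=12m_0t\ell\abs{k}$ and supported on the elements prime to $\fm$. The sum over $\gamma$ is thus $G^{-3/2}$ times the sum of Lemma~\ref{lem:tau}, with
\[
U(z):=\Bigl(\frac z{\abs{z}}\Bigr)^{\pm1}\frac{\Psi(\abs{z}^2)}{\abs{z}^3}\int_\R\Phi(x)\exp\Bigl(-\frac{G\Nm\beta\abs{z}^2}{Yx}\Bigr)e\Bigl(-\frac{kMx}{\ell G\abs{z}^2}\Bigr)\dd x.
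\]
Differentiation in $z$ produces powers of $G\Nm\beta/Y$ and of $kM/(\ell G)$. The former are absorbed by the exponential, and the latter by integration by parts in $x$. Hence the derivatives of $U$ of order at most $4$ are $O(1)$. By \eqref{eq:ell} and \eqref{eq:ranges}, we have $\fm\ll X^\epsilon tq^2K$. Therefore
\[
\cE(\beta,G)\ll X^\epsilon\frac{MK_1}{\sqrt{\Nm\beta}}(tq^2K)^{14}G^{-1/45}\ll X^\epsilon q^{29}(tK)^{14}Y^{44/45}.
\]
Summing over $\beta$ and $G$, adding \eqref{eq:tail} and choosing $B=Y^{1/60}$, we obtain \eqref{eq:c}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

We begin with the local integrals. Let $p\geq5$ and $\re z\geq-1/8$. If $x$ is a unit, then \eqref{eq:euler} gives
\[
\cL_p^\pm(x,z)=1+\frac{\lambda_p(x)}{p^{1/2+z}}+\frac{\lambda_p(x)^2-1}{p^{1+2z}}+O(p^{-9/8}).
\]
If $v_p(x)=1$, then $\cL_p^\pm(x,z)=1$. If $v_p(x)=v\geq2$, then $\cL_p^\pm(x,z)\ll p^{v/4}$, because $P_p^\pm$ has degree at most $2v$. By \eqref{eq:lam},
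\begin{equation}\label{eq:locint}
\int_{\Z_p}\cL_p^\pm(x,z)\dd x=1+\frac{\chi_{-3}(p)}{p^{1+2z}}+O(p^{-9/8}),\qquad\int_{\Z_p}\abs{\cL_p^\pm(x,z)}\dd x\ll1.
\end{equation}
Define $I^\pm(W,z)$ for $\re z>0$ by replacing $\cL_p^\pm(x)$ with $\cL_p^\pm(x,z)$ in \eqref{eq:I}. By \eqref{eq:locint}, it is the product of $L(1+2z,\chi_{-3})$ and of a function that is holomorphic and $O(q^\epsilon)$ for $\re z\geq-1/8$. Its value at $z=0$ is $I^\pm(W)$.

If $q>X$ or if $X$ is bounded, the theorem follows from this bound for $I^\pm(W)$ and from the convexity bound for $L(E(d),1)$. We assume from now on that $q\leq X$ and that $X$ is large.

Insert Lemma~\ref{lem:exact}. Only the pairs $(b,n)$ with $b\leq2X$ occur. Fix such a pair and a sign. Detect the condition $(d/b,b)=1$ by a sum of $\mu(s)$ over $s\mid(d/b,b)$, and write $d=bsm$. For each $s$, the sum over $\alpha$ and $m$ is $O(30^{\omega(b)})$ times a sum of the shape considered in \S\ref{sec:off}, with $q$ replaced by $qb^*$ and
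\begin{equation}\label{eq:param}
t=bs,\qquad M=\frac X{bs},\qquad Y=\frac{\kappa X}n,\qquad K=\frac{\kappa bs}n.
\end{equation}
We split it into its zero frequency and the error $\cE$.

\subsubsection*{The zero frequency}
After summation over $s$, $b$ and $n$, the zero frequencies give
\begin{equation}\label{eq:zero}
\sum_{\substack{(b,n)\\b\leq2X}}\sum_\alpha\frac{\nu(\alpha)\langle Wc_{b,n}^\pm\chi_\alpha\rangle}{\sqrt{\Nm\alpha}}\int_\R\Phi\Bigl(\frac xX\Bigr)\exp\Bigl(-\frac{n\Nm\alpha}{\kappa x}\Bigr)\dd x.
\end{equation}
The mean value is $O(30^{\omega(b)}/b)$, and it vanishes unless $\alpha\in\cB_{qb}$. The integral is $O(X^{1+\epsilon}(n\Nm\alpha)^{-\epsilon})$. Since $b$ is squarefull, \eqref{eq:B} shows that removing the condition $b\leq2X$ costs $O(X^{1/2+\epsilon})$. By \eqref{eq:expand} and the Chinese remainder theorem, the completed sum is
\[
\frac1{2\pi i}\int_{(2)}I^\pm(W,z)\Gamma(z)\int_\R\Phi\Bigl(\frac xX\Bigr)(\kappa x)^z\dd x\dd z.
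\]
We move the line to $\re z=-1/8$ and find that \eqref{eq:zero} equals
\[
I^\pm(W)X\int_\R\Phi(x)\dd x+O(X^{7/8+\epsilon}).
\]
The two signs together give the main term of the theorem.

\subsubsection*{The error terms}
Write $n=an_1$, where $a$ is the product of the primes $p\geq5$ that divide $n$ exactly once. From \eqref{eq:pairs}, we have
\[
a^2\mid b,\qquad b\mid n^2,\qquad s\mid n,\qquad b^*\leq n_1^{1/5}.
\]
In particular $a\leq\sqrt{2X}$. For a given $n$, the sum of $30^{\omega(b)}$ over the possible $b$ and $s$ is $O(n^\epsilon)$. The part of $n_1$ prime to $6$ is squarefull, so that $\sum n_1^{-1/2-\epsilon}$ converges. Put $\delta_1:=10^{-9}$ and $\delta_2:=10^{-5}$. We distinguish three ranges.

If $n_1>X^{\delta_1}$, we use \eqref{eq:a}. The total is
\[
\ll qX^{1+\epsilon}\sum_{n_1>X^{\delta_1}}n_1^{-4/5+\epsilon}\ll qX^{1-\delta_1/4+\epsilon}.
\]

If $n_1\leq X^{\delta_1}$ and $a>X^{\delta_2}$, then \eqref{eq:param} gives $\min(K,Y)\geq\kappa a/(2n_1)\geq1$. By \eqref{eq:b}, the total is
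\[
\ll q^2X^{1+\epsilon}\sum_{n_1\leq X^{\delta_1}}n_1^2\sum_{a>X^{\delta_2}}a^{-1-1/320}\ll q^2X^{1+3\delta_1-\delta_2/320+\epsilon}.
\]

In the remaining range, $n\leq X^{2\delta_2}$ and $Y\geq1$. We have $b^*\leq n$, $t\leq n^3$ and $K\ll n^2$. By \eqref{eq:c}, the total is
\[
\ll q^{29}X^{1-1/180+\epsilon}\sum_{n\leq X^{2\delta_2}}n^{99}\ll q^{29}X^{1+200\delta_2-1/180+\epsilon}.
\]
Theorem~\ref{thm:A} follows, with $\delta=10^{-10}$.

\section{Extremal orders}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:res}

Take $j=5$, $\varsigma=1$, $r=1$, and $\psi_p(v)=0$ for $v\geq2$. On the class $d\equiv1\pmod{q_0}$, we then have $\psi=\mu^2$. Moreover, $\cL_p^+=\cL_p^-$ is a nonnegative function, which we denote by $\cL_p$.

The curve $y^2=x^3+1$ has conductor $36$ and root number $1$. By \S\ref{sec:loc}, we have $w_1=1$, and for every squarefree $d>1$ in our class,
\begin{equation}\label{eq:5/12}
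N_{E(d)}=36d^2,\qquad S(E(d))=A_1d^{5/6}L(E(d),1).
\end{equation}

Let $c_0>0$ be a small constant. Put
\[
y:=\log X,\qquad H:=c_0\sqrt{\frac{\log X}{\log\log X}},\qquad Z:=X^{\delta/100}.
\]
Let $\mathcal P$ be the set of primes $p\equiv1\pmod3$ in $(y,y^2]$, so that
\begin{equation}\label{eq:mertens}
\sum_{p\in\mathcal P}\frac1p=\frac{\log2}2+o(1).
\end{equation}
In this proof, $m$ and $n$ run over the squarefree products of primes of $\mathcal P$. Put $\rho(p):=H/\sqrt p$, which is $o(1)$ uniformly on $\mathcal P$, and extend $\rho$ and $p\mapsto\lambda_p$ multiplicatively. Define
\[
R(d):=\sum_{n\leq Z}\rho(n)\lambda_n(d).
\]
By \eqref{eq:lam} and periodicity,
\begin{equation}\label{eq:den}
\sum_{X\leq d\leq2X}R(d)^2\leq X\prod_{p\in\mathcal P}[1+2\rho(p)^2]+O(Z^6)\ll X\prod_{p\in\mathcal P}[1+2\rho(p)^2].
\end{equation}

Fix a nonzero $\Phi$ with $0\leq\Phi\leq1$. Apply Theorem~\ref{thm:A} to the restriction of $Z^{-2}\lambda_m\lambda_n$ to our class, with $q=q_0mn$. We obtain
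\begin{multline}\label{eq:num}
\sum_{d\equiv1\ (\mathrm{mod}\ q_0)}\mu(d)^2R(d)^2L(E(d),1)\Phi\Bigl(\frac dX\Bigr)\\
=CX\sum_{m,n\leq Z}\rho(m)\rho(n)\prod_{p\,\|\,mn}u_1(p)\prod_{p^2\mid mn}u_2(p)+O(Z^{62}X^{1-\delta}),
\end{multline}
where $C$ is a constant and
\[
u_i(p):=\int_{\Z_p}\lambda_p(x)^i\cL_p(x)\dd x\Bigm/\int_{\Z_p}\cL_p(x)\dd x.
\]
The integrals of the $\cL_p$ are positive, so $C>0$ by \eqref{eq:locint}. The error term is $o(X)$. Equations \eqref{eq:euler} and \eqref{eq:lam} give, for $p\in\mathcal P$,
\[
u_1(p)=\frac2{\sqrt p}+O\Bigl(\frac1p\Bigr),\qquad u_2(p)=2+O\Bigl(\frac1{\sqrt p}\Bigr).
\]
In particular, both are positive.

We remove the conditions $m,n\leq Z$ by Rankin's method, with the exponent $a:=1/\log y$. Since $p^a\leq e^2$ on $\mathcal P$, the terms that we add have sum at most
\[
Z^{-a}\prod_{p\in\mathcal P}\bigl[1+2\rho(p)u_1(p)p^a+\rho(p)^2u_2(p)p^{2a}\bigr]\leq\exp\Bigl(-\frac{\delta\log X}{100\log\log X}+O(H^2)\Bigr).
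\]
This is $o(1)$ if $c_0$ is small enough. The completed sum is
\begin{align*}
\prod_{p\in\mathcal P}\bigl[1+2\rho(p)u_1(p)+\rho(p)^2u_2(p)\bigr]
&=\prod_{p\in\mathcal P}[1+2\rho(p)^2]\Bigl(1+[4+o(1)]\frac Hp\Bigr)\\
&=e^{[2\log2+o(1)]H}\prod_{p\in\mathcal P}[1+2\rho(p)^2]
\end{align*}
by \eqref{eq:mertens}. Compare \eqref{eq:num} with \eqref{eq:den}. Since $2\log2>1$, for large $X$ there is a squarefree $d\equiv1\pmod{q_0}$ in $[X,2X]$ with $L(E(d),1)\geq e^H$. For this $d$, the Mordell--Weil and Tate--Shafarevich groups are finite, and \eqref{eq:5/12} gives the theorem with $c=c_0/2$.

\subsection{Proof of Proposition~\ref{prop:C}}

The curves over $\Q$ with complex multiplication fall into thirteen isomorphism classes over $\overline\Q$. Hence they fall into finitely many classes over each of $\R$, $\Q_2$ and $\Q_3$. Let $\Delta_E$ be the minimal discriminant. The number $\Omega_E\abs{\Delta_E}^{1/12}$ depends only on the class over $\R$, so $\Omega_E^{-1}\ll\abs{\Delta_E}^{1/12}$. The valuations of $\Delta_E$ at $2$ and $3$ are bounded. At a bad prime $p\geq5$, the reduction is additive and potentially good, so that $v_p(N_E)=2$ and $v_p(\Delta_E)\leq10$. Thus $\abs{\Delta_E}\ll N_E^5$. The torsion subgroup has bounded order, and we conclude by \eqref{eq:bsd}.

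\section{Mean orders}

\subsection{Proof of Theorem~\ref{thm:D}}

Take $j=1$, and fix $\varsigma$ and an admissible $r$. For $p\geq5$, let $t_p(d):=1/c_p(E(d))$ if $p^6\nmid d$, and $t_p(d):=0$ otherwise. If $v_p(d)=v$, the class of $E(d)$ over $\Q_p$ is determined by $v$ and by $d/p^v$ modulo $p$. So $t_p$ is periodic modulo $p^6$. It takes values in $[0,1]$ and equals $1$ when $p^2\nmid d$. For $\Phi\geq0$, consider
\[
\Sigma(X):=\sum_{d\equiv r\ (\mathrm{mod}\ q_0)}L(E(d),1)\Phi\Bigl(\frac dX\Bigr)\prod_{p\geq5}t_p(d).
\]

Fix $y\geq5$, and let $W_y$ be the restriction of $\prod_{5\leq p\leq y}t_p$ to the class of $r$. The product $\prod_{p>y}t_p(d)$ lies between two weights: the constant $1$, and the indicator function of the $d$ such that $p^2\nmid d$ for all $p>y$. Since $L(E(d),1)\geq0$, Theorem~\ref{thm:A} applied to $W_y$ and to these two weights bounds the upper and lower limits of $\Sigma(X)/X$.

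For the two weights, the Euler factors of $I^\pm(W_y)$ at the primes $p\leq y$ are the same. For $p\geq5$, they differ by $O(p^{-2})$ from the integrals \eqref{eq:locint} at $z=0$, so their product converges as $y\to+\infty$. In both cases, the product of the factors at $p>y$ tends to $1$. The two bounds therefore have the same limit. We deduce that
\[
\Sigma(X)=C_{\varsigma,r}X\int_\R\Phi(x)\dd x+o(X),
\]
with $C_{\varsigma,r}\geq0$ independent of $\Phi$. For $\varsigma=r=1$, keeping only the squarefree $d$ shows, as in \S\ref{sec:res}, that $C_{1,1}>0$.

Now replace $\Phi(x)$ by $x^{1/6}\Phi(x)$ and use \eqref{eq:shaL}. There are $O(\sqrt X)$ curves with nontrivial torsion in the sum. Their conductors are $O(X)$, so their central values are $O(X^{1/4+\epsilon})$ by convexity, and they contribute $O(X^{11/12+\epsilon})$. Hence
\[
\sum_{\substack{d\equiv r\ (\mathrm{mod}\ q_0)\\d\text{ sixth-power-free}}}S(E_{\varsigma d})\Phi\Bigl(\frac dX\Bigr)=A_rC_{\varsigma,r}X^{7/6}\int_\R x^{1/6}\Phi(x)\dd x+o(X^{7/6}).
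\]
By a partition of unity, this holds for every smooth $\Phi\geq0$ with compact support in $(0,+\infty)$. By positivity, it then holds for the indicator function of $(1,2]$. Summing over dyadic intervals, over $r$ and over $\varsigma$, we obtain the first formula.

For the second formula, take $j=5$, $\varsigma=1$ and the weight of \S\ref{sec:res}, and let $r$ run over the classes divisible neither by $4$ nor by $9$. The Tamagawa numbers in \eqref{eq:shaL} equal $1$, so Theorem~\ref{thm:A} applies directly. We finish in the same way, with the exponent $5/6$ in place of $1/6$.

\section{Index of notation}

\begin{center}
\begin{tabular}{|l|l||l|l|}
\hline
$S(E)$, $\Omega_E$, $c_p$ & \eqref{eq:bsd} & $m_0$, $\eta$, $\theta$, $\Gamma(\fm)$ & \S\ref{sec:rec}\\
$E(d)$, $q_0$, $w_r$, $\psi$ & \S\ref{sec:tm} & $\nu$, $\lambda_p$, $A_r$ & \S\ref{sec:loc}\\
$L_p(x,z)$, $w_p$ & \S\ref{sec:tm} & $g$, $\tau$ & \eqref{eq:gauss}\\
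$\sigma_p$, $\cL_p^\pm(x)$ & \eqref{eq:locdef} & $b^*$, $c^\pm_{b,n}$, $\kappa$, $w^\pm$ & \S\ref{sec:exact}\\
$I^\pm(W)$ & \eqref{eq:I} & $\cL_p^\pm(x,z)$ & \eqref{eq:Lz}\\
$\chi_\alpha$, $\check e$, $\langle f\rangle$, $\sum^\flat$ & \S\ref{sec:not} & $\cB_q$, $\Phi_\alpha$, $\Delta(\alpha)$, $\cE$ & \S\ref{sec:off}\\
\hline
\end{tabular}
\end{center}

\end{document}
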